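\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Proposition}[theorem]{Proposition}
\newtheorem{Lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{Definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\B}{\mathbb B}
\newcommand{\Ann}{\mathbb A}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\kk}{\mathsf k}
\newcommand{\g}{\mathsf g}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Non-Abelian $X$-ray transforms of finite energy:\\ a Plancherel theorem, sharp uniqueness and statistical guarantees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The recovery of a skew-Hermitian matrix field from its non-Abelian $X$-ray transform is studied without any smoothness hypothesis. It is proved that a compactly supported field in $L^2(\R^2)$ is determined by its transform, even when only a set of directions of positive measure is used. The same holds for unitary connections, up to gauge. The result is sharp, since uniqueness fails in weak $L^2$. The proof rests on a resolvent bound for transport equations with complex directions, which also yields a non-linear Plancherel theorem. Further consequences are a stability estimate whose constant is polynomial in the $L^2$-norms of the fields, the invertibility of the Fisher information operator at all continuous and many discontinuous fields, and the consistency of Bayesian inference with a Gaussian prior at every square integrable ground truth.
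\end{abstract}

\section{Introduction}

Let $\Phi$ be a field of skew-Hermitian $n\times n$ matrices on the closed unit disk $M$. Its non-Abelian $X$-ray transform assigns to an oriented chord $\gamma:[0,\tau]\to M$ the unitary matrix $C_\Phi(\gamma)=U(0)$, where
\[
\dot U(t)+\Phi(\gamma(t))U(t)=0,\qquad U(\tau)=\id .
\]
In neutron spin tomography \cite{H}, $\Phi$ takes values in $\mathfrak{so}(3)$ and represents a magnetic field, and $\|\Phi\|_{L^2}^2$ is proportional to its energy. One observes
\begin{equation}\label{model}
Y_i=C_\Phi(X_i)+\sigma\varepsilon_i,\qquad i=1,\dots,N,
\end{equation}
along random chords $X_i$, with Gaussian errors $\varepsilon_i$. This model has been a main test case for the theory of Bayesian non-linear inversion. Monard, Nickl and Paternain proved posterior consistency in \cite{MNP19}. In \cite{MNP21} they inverted the Fisher information operator at fields in $C_c^\infty(M)$ and deduced a Bernstein--von Mises theorem.

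Every such guarantee presupposes that the data determine the field, and so far this has required smoothness. In the plane, uniqueness is due to Novikov \cite{No} for small fields and to Eskin \cite{E} for smooth fields of compact support. It extends to smooth fields on simple surfaces \cite{PSU,PS}; see also \cite{B,BP,EG}. For large fields the weakest published hypothesis we know of is that of \cite[Theorem 2.1]{MNP19}, which needs $\Phi\in C^1$ and has a constant exponential in $\|\Phi\|_{C^1}$. Recent low-regularity results such as \cite{KMS} concern the unweighted linear transform. These results do not give identifiability on the space of continuous fields, which is the parameter space in \cite{MNP21}, nor for fields with jumps.

Some hypothesis is necessary. If $\mathsf J\in\mathfrak{so}(n)$ generates a plane rotation, so that $e^{2\pi\mathsf J}=\id$, then
\begin{equation}\label{ghost}
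\Phi(x)=\frac{2\,\mathsf J}{\sqrt{1-|x|^2}}
\end{equation}
integrates to $2\pi\mathsf J$ over every chord, and hence $C_\Phi\equiv\id=C_0$. This field lies in weak $L^2$, and so in $L^p$ for all $p<2$. The exponent $2$ is also critical for the scaling $\Phi\mapsto r\Phi(r\,\cdot)$ of the problem.

We show that \textit{finite energy is enough}. The map $\Phi\mapsto C_\Phi$ is injective on $L^2(M)$, and it remains so when the directions of the chords are confined to an arbitrary set of positive measure. We also prove that the transform obeys a \textit{non-linear Plancherel theorem}: the energy of $\Phi$ is an integral of logarithms of Szeg\H o--Widom determinants of the data, plus a non-negative term which accounts for bound states. In particular the non-linear transform gains half a derivative, with the same constant as the Radon transform, however strong the field is. These results are comparable to those of Astala and P\"aiv\"arinta \cite{AP} and of Nachman, Regev and Tataru \cite{NRT} for the planar Calder\'on problem, though the methods differ.

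The proof starts, as in \cite{ABK,No2,No,E}, by letting the direction of the lines become a complex number $\mu$ in the unit disk. The transport operator then turns into an operator of Cauchy--Riemann type. For smooth fields one controls it up to $|\mu|=1$ by holomorphic integrating factors. For $L^2$ fields these need not be integrable, and a small $L^2$-norm does not help, since a field of small energy can be very strong along a thin tube. We use two other facts instead. The first is that the resolvent is a \textit{quotient of two bounded holomorphic functions} of $\mu$, the denominator being a determinant whose value at $\mu=0$ is $\exp(-\|\Phi\|_{L^2}^2/4\pi)$. The second is a bound for the \textit{logarithm} of a solution, uniform in $\mu$, which allows us to cancel the denominator when the data vanish.

Several ingredients are borrowed. The form of the Plancherel identity is modelled on the trace formula of Zakharov and Shabat \cite{ZS} for the $SU(2)$ non-linear Fourier transform (see \cite{AMT}), and the bound states correspond to Ward's solitons \cite{Wa}, as in \cite{No}. Writing determinants and Green's functions as fermionic expectations is classical in quantum field theory, where it leads to bounds for Dirac determinants; see \cite{BFS}, and \cite{GLM} for the related Evans function. The new point is that the resulting resolvent bound is uniform up to the real directions.

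Our results are confined to straight lines and unitary structure groups. We do not know whether the logarithmic modulus in Theorem \ref{stab} is optimal, and we do not prove a Bernstein--von Mises theorem at finite energy.

Section \ref{main} contains the main results and Section \ref{general} the linear theory behind them. The proofs occupy Sections \ref{prf1} and \ref{prf2}. We write $\B_r$ for the open disk of radius $r$ in $\R^2$, $\Ann=\B_3\setminus\B_2$, and $\D$ for the open unit disk of the variable $\mu$. Functions on $M$ are extended by zero. Matrices carry the Frobenius norm $|\cdot|$, and $\|\cdot\|$ is the $L^2$-norm of a function or the norm of an operator. The letter $c$ denotes constants depending at most on the size of the matrices, unless indicated otherwise. For Schatten classes $\mathfrak S_p$ and regularised determinants $\det_p$ we refer to \cite{Si}, and for Hardy spaces of Hilbert space valued functions to \cite{RR}.

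\section{Main results for non-Abelian $X$-ray transforms}\label{main}

\subsection{General setting}

For $\phi\in[0,2\pi)$ let $v=(\cos\phi,\sin\phi)$ and $v^\perp=(-\sin\phi,\cos\phi)$, and write $x=tv+sv^\perp$. The oriented lines meeting $M$ are indexed by $(s,\phi)\in[-1,1]\times[0,2\pi)$, and $\lambda$ is the uniform probability measure on this set.

A \textit{pair} $\mathcal A=(A,\Phi)$ consists of a connection $A=A_1dx_1+A_2dx_2$ and a field $\Phi$, with $A_1,A_2,\Phi\in L^2(M,\mathfrak u(n))$. We identify it with the function $\Phi(x)+A_x(v)$, and set $\|\mathcal A\|^2=\|A\|^2+\|\Phi\|^2$. For every $\phi$ and almost every $s$, the equation
\[
\partial_tU+\mathcal AU=0,\qquad U=\id\ \text{ for } t\ge1,
\]
has a unique absolutely continuous solution $U_{\mathcal A}$, which is unitary. We put $C_{\mathcal A}(s,\phi)=U_{\mathcal A}|_{t=-1}$, and write $C_\Phi$ when $A=0$.

\subsection{Uniqueness at finite energy}

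\begin{theorem}\label{unique}
Let $\Sigma\subset[0,2\pi)$ have positive measure, and let $\mathcal A=(A,\Phi)$ and $\mathcal A'=(A',\Phi')$ be pairs with $C_{\mathcal A}=C_{\mathcal A'}$ almost everywhere on $[-1,1]\times\Sigma$. Then there is $W\in H^1_{loc}(\R^2,U(n))$, equal to $\id$ outside $M$, such that
\[
A'=W^{-1}dW+W^{-1}AW,\qquad \Phi'=W^{-1}\Phi W .
\]
In particular, if $A=A'=0$ then $\Phi=\Phi'$.
\end{theorem}

By slicing, a compactly supported field in $L^2(\R^d,\mathfrak u(n))$, $d\ge3$, is determined by its transform along the lines parallel to one fixed plane. The example \eqref{ghost}, placed on the unit ball, shows in every dimension that $L^2$ cannot be replaced by weak $L^2$.

\subsection{A non-linear Plancherel theorem}

Let $P_\pm$ be the projections of $L^2(\R,\C^n)$ onto positive and negative frequencies. For fixed $\phi$ we regard $C_\Phi(\cdot,\phi)$, extended by $\id$, as a multiplication operator, and define
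\[
H_\phi=P_-C_\Phi(\cdot,\phi)P_+,\qquad
\mathcal S_\Phi(\phi)=-\log\det(1-H_\phi^*H_\phi)=\sum_{k\ge1}\frac1k\tr(H_\phi^*H_\phi)^k\in[0,\infty].
\]
This determinant is the continuous analogue of the constant in the Szeg\H o--Widom limit theorem \cite{Wi}.

\begin{theorem}\label{planch}
For every $\Phi\in L^2(M,\mathfrak u(n))$,
\begin{equation}\label{pl1}
\int_0^{2\pi}\mathcal S_\Phi(\phi)\,d\phi\le\|\Phi\|^2,
\qquad
\int_0^{2\pi}\!\!\iint_{\R^2}\frac{|C_\Phi(s,\phi)-C_\Phi(s',\phi)|^2}{|s-s'|^2}\,ds\,ds'd\phi\le8\pi^2\|\Phi\|^2 .
\end{equation}
If $\Phi\in C_c^\infty(M,\mathfrak u(n))$, then
\begin{equation}\label{pl2}
\|\Phi\|^2=\int_0^{2\pi}\mathcal S_\Phi(\phi)\,d\phi+4\pi\log\frac1{|\vartheta(0)|},
\end{equation}
where $\vartheta$ is the inner factor of the function $a\in H^\infty(\D)$ in \eqref{adef}. The zeros of $\vartheta$ are the points $\mu\ne0$ for which $(\mu\partial+\mu^{-1}\bar\partial+\Phi)w=0$ has a non-zero solution vanishing at infinity. The last term in \eqref{pl2} is zero when $\|\Phi\|_\infty<1/6$.
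\end{theorem}

Linearising at $\Phi=0$ turns both inequalities in \eqref{pl1} into the Plancherel formula for the Radon transform, so the constants are optimal.

\subsection{Stability and the information operator}

As in \cite{MNP21}, the quantities of interest are averages $\langle\Phi,\psi\rangle_{L^2}$. We measure them in the norm
$\|h\|_*=\sup\{|\langle h,\psi\rangle_{L^2}|:\|\psi\|_{C^1(\R^2)}\le1\}$.

\begin{theorem}\label{stab}
Let $\Phi,\Psi\in L^2(M,\mathfrak u(n))$, $E=1+\|\Phi\|^2+\|\Psi\|^2$ and $\delta=\|C_\Phi-C_\Psi\|_{L^2_\lambda}\le1/2$. Then
\[
\|\Phi-\Psi\|_*\le\frac{c\,E^{3/2}}{\sqrt{\log(1/\delta)}} .
\]
For each harmonic polynomial $p$ we also have $|\int_M(\Phi-\Psi)p\,dx|\le c_p\,e^{nE}\delta$.
\end{theorem}

Slightly more regularity gives the optimal estimate. Let $\mathcal Y$ be the closure of $C_c^\infty(M,\mathfrak u(n))$ in the norm
\[
\|\Phi\|_{\mathcal Y}^2=\operatorname*{ess\,sup}_{s,\phi}\int|\Phi(tv+sv^\perp)|^2dt .
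\]
It contains every bounded field that is continuous outside a compact set meeting each line in length zero. Indeed, by Dini's theorem the length of a line inside a small neighbourhood of that set is uniformly small. So $\mathcal Y$ contains $C(M,\mathfrak u(n))$, and also fields that jump across finitely many strictly convex arcs.

Let $H_M^{-1/2}$ be the space of elements of $H^{-1/2}(\R^2)$ supported in $M$; its dual is $H^{1/2}(M)$. Let $\mathbb I_\Phi$ be the linearisation of $\Phi\mapsto C_\Phi\in L^2_\lambda$.

\begin{theorem}\label{info}
Let $\mathcal K$ be a compact subset of $\mathcal Y$ consisting of bounded fields. Uniformly in $\Phi,\Psi\in\mathcal K$ and $h\in L^2(M)$,
\[
\|C_\Phi-C_\Psi\|_{L^2_\lambda}\simeq\|\Phi-\Psi\|_{H^{-1/2}},\qquad
\|\mathbb I_\Phi h\|_{L^2_\lambda}\simeq\|h\|_{H^{-1/2}} .
\]
Hence the information operator $\mathbb I_\Phi^*\mathbb I_\Phi:H_M^{-1/2}\to H^{1/2}(M)$ is an isomorphism.
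\end{theorem}

At each such $\Phi$, the information bound $\sup_h|\langle h,\psi\rangle|^2/\|\mathbb I_\Phi h\|^2$ is therefore finite exactly when $\psi\in H^{1/2}(M)$. For smooth fields, related results are in \cite{MNP17,MNP21,BN}; the last two use the fan-beam measure in place of $\lambda$.

\subsection{Application to Bayesian inference}

Consider data $D_N=(Y_i,X_i)_{i\le N}$ from \eqref{model}, where $\Phi=\theta\in L^2(M,\mathfrak{so}(n))$, $\sigma>0$ is fixed, the $X_i\sim\lambda$, and the entries of the $\varepsilon_i$ are standard normal, all independent. Denote their law by $P_\theta^N$. Tile the plane by squares $Q$ of side $1/J$, $J=\lceil N^{2/5}\rceil$, and let the prior $\Pi$ be the law of
\[
\theta=\frac1J\sum_{Q:\,|Q\cap M|>0} g_Q\,\frac{1_{Q\cap M}}{|Q\cap M|^{1/2}},
\]
where the $g_Q$ are independent standard Gaussian elements of $\mathfrak{so}(n)$. Thus the interior pixels simply take the values $g_Q$.

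\begin{theorem}\label{post}
For every $r>0$ there is $K=K(r,n,\sigma)$ such that
\[
\sup_{\|\theta_0\|\le r}E_{\theta_0}^N\,\Pi\big(\|\theta-\theta_0\|_*>K/\sqrt{\log N}\ \big|\ D_N\big)\to0 .
\]
If instead the $X_i$ are uniform on $[-1,1]\times\Sigma$, $|\Sigma|>0$, the same holds with any fixed $\epsilon>0$ in place of $K/\sqrt{\log N}$.
\end{theorem}

By \eqref{ghost}, no procedure is consistent on all of $L^p(M)$ when $p<2$.

\section{Transport equations with complex directions}\label{general}

Let $\Theta=(A,\Phi)$ be a pair of $m\times m$ matrices. With $z=x_1+ix_2$ and $\mu\neq0$, set
\[
X_\mu=\mu\partial+\mu^{-1}\bar\partial,\qquad \Theta_\mu=\Phi+\mu A_++\mu^{-1}A_-,\qquad A_\pm=\tfrac12(A_1\mp iA_2).
\]
At $\mu=e^{i\phi}$ we have $X_\mu+\Theta_\mu=\partial_t+\Theta$. For $\mu=e^{-\eta+i\phi}\in\D$ and $\kappa=\tanh\eta$,
\begin{equation}\label{frame}
X_\mu+\Theta_\mu=\cosh\eta\,(\partial_t+i\kappa\partial_s+B),\qquad
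B=\frac{\Phi}{\cosh\eta}+A(v)+i\kappa A(v^\perp).
\end{equation}
The operator $X_\mu$ has the fundamental solution
\begin{equation}\label{green}
\frac{\mu}{\pi(z-\mu^2\bar z)}=\frac1{\cosh\eta}\cdot\frac1{2\pi(\kappa t+is)} .
\end{equation}
Let $G_\mu$ be convolution with \eqref{green}, acting on $L^2(\B_3,\C^m)$. Then $G_\mu/\mu$ maps into $H^1(\B_3)$, locally uniformly in $\mu\in\D$, so it is a holomorphic function on $\D$ with values in $\mathfrak S_3$.

\begin{Definition}
A \textit{bounded resolvent} for $\Theta$ consists of bounded holomorphic functions $a$ and $R$ on $\D$, with values in $\C$ and in the operators on $L^2(\B_3,\C^m)$ respectively, such that $a(0)\ne0$, $R(0)=0$, and the following hold for $\mu\ne0$.
\begin{enumerate}
\item[(R1)] $(X_\mu+\Theta_\mu)R(\mu)f=a(\mu)f$ for $f\in L^2(\B_3)$, and $R(\mu)(X_\mu+\Theta_\mu)w=a(\mu)w$ for $w\in C_c^\infty(\B_3)$.
\item[(R2)] If $a(\mu)\ne0$, $f\in L^2(M)$ and $u=R(\mu)f/a(\mu)$, then
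\[
\int_{\B_2}\log(1+|u|^2)\,dx\le c\big(1+\|\Theta\|^2+|\mu|^2\|f\|^2+\|u\|^2_{L^2(\Ann)}\big).
\]
\end{enumerate}
\end{Definition}

\begin{theorem}\label{resolvent}
(a) If $A=0$, then $\Theta$ has a bounded resolvent with
\[
|a|\le1,\qquad\|R\|\le6,\qquad a(0)=e^{-\|\Theta\|^2/4\pi}.
\]
If $\Theta$ is also bounded, one may require that $R=aG-R\Theta G$.

(b) If $\Theta$ is any pair supported in $\overline\B_{1/2}$, it has a bounded resolvent after the addition of a suitable smooth connection supported in $\{1/2<|x|<1\}$.
\end{theorem}

Let $f$ be the sum of a function and a one-form, with coefficients in $L^2(M,\C^m)$. Define $f_\mu$ in the same way as $\Theta_\mu$. Let $u=T_\Theta f$ solve
\[
\partial_tu+\Theta u=f,\qquad u=0\ \text{ for }t\ge1,
\]
and write $u_\phi=u(\cdot,\phi)$. The attenuated $X$-ray transform is $I_\Theta f=-u|_{t=-1}$. As $\Theta$ is skew-Hermitian, $|u|\le\int|f|\,dt$ on each line.

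\begin{theorem}\label{linear}
If $I_\Theta f=0$ almost everywhere on $[-1,1]\times\Sigma$, where $|\Sigma|>0$, then $T_\Theta f$ is independent of $\phi$ and vanishes outside $M$.
\end{theorem}

\section{Proofs of Theorems \ref{resolvent} and \ref{planch}}\label{prf1}

\subsection{A finite-dimensional estimate}

Let $\mathcal V$ be a finite-dimensional Hilbert space, and $\mathsf H$ an invertible Hermitian operator on it, with positive and negative spectral projections $P_\pm$. On $L^2([-3,3],\mathcal V)$, the inverse $\g$ of $\partial_t-\mathsf H$ under the boundary conditions
\begin{equation}\label{bc}
P_-w(-3)=0,\qquad P_+w(3)=0
\end{equation}
has kernel $e^{(t-t')\mathsf H}(1_{t>t'}P_--1_{t<t'}P_+)$.

On the exterior algebra $\bigwedge\mathcal V$ let $\epsilon(f)=f\wedge\cdot$ and $\iota(h)=\epsilon(h)^*$. These operators have norms $|f|$ and $|h|$. For an operator $L$ on $\mathcal V$ and an orthonormal basis $(e_j)$ put $\dG(L)=\sum_j\epsilon(Le_j)\iota(e_j)$. Then
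\begin{equation}\label{car}
\iota(h)\epsilon(f)+\epsilon(f)\iota(h)=\langle f,h\rangle,\qquad[\iota(h),\dG(L)]=\iota(L^*h).
\end{equation}
Let $\Omega$ be a unit vector in the top exterior power of $P_+\mathcal V$. Given a continuous function $B:[-3,3]\to\mathrm{End}(\mathcal V)$, define
\[
\mathcal E=\tr(\mathsf HP_+)-\dG(\mathsf H),\qquad\mathcal B(t)=\dG(B(t))-\tr(P_+B(t)).
\]
The eigenvalues of $\dG(\mathsf H)$ are the sums over subsets of the eigenvalues of $\mathsf H$, so $\mathcal E\ge0$. Let $\mathcal T(t,t')$ be the propagator of $\dot\psi=-(\mathcal E+\mathcal B(t))\psi$.

\begin{Lemma}\label{fock}
Suppose $\mathcal E+\re\mathcal B(t)\ge-\gamma(t)$, and let $\gamma_*=\int_{-3}^3\gamma$. Then
\[
d:={\det}_2(1+\g B)=\langle\mathcal T(3,-3)\Omega,\Omega\rangle,\qquad|d|\le e^{\gamma_*},
\]
and if $d\ne0$ then $\|d\,(1+\g B)^{-1}\g\|\le6e^{\gamma_*}$.
\end{Lemma}

\begin{proof}
Put $d'=\langle\mathcal T(3,-3)\Omega,\Omega\rangle$ and define a kernel $\mathsf r$ by
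\[
\langle\mathsf r(t,t')f,h\rangle=
\begin{cases}
\phantom{-}\langle\mathcal T(3,t)\,\iota(h)\,\mathcal T(t,t')\,\epsilon(f)\,\mathcal T(t',-3)\Omega,\Omega\rangle,&t>t',\\
-\langle\mathcal T(3,t')\,\epsilon(f)\,\mathcal T(t',t)\,\iota(h)\,\mathcal T(t,-3)\Omega,\Omega\rangle,&t<t'.
\end{cases}
\]
Since $\|\mathcal T(t,t')\|\le\exp\int_{t'}^t\gamma$ for $t\ge t'$, both $|d'|$ and $\|\mathsf r(t,t')\|$ are at most $e^{\gamma_*}$. By \eqref{car},
\[
(\partial_t-\mathsf H+B(t))\,\mathsf r(t,t')=d'\,\delta(t-t').
\]
Moreover $\mathsf r(\cdot,t')$ satisfies \eqref{bc}, because $\iota(h)\Omega=0$ for $h\in P_-\mathcal V$ and $\epsilon(h)\Omega=0$ for $h\in P_+\mathcal V$. Hence $(1+\g B)\mathsf r=d'\g$, and the operator $\mathsf r$ has norm at most $6e^{\gamma_*}$.

It remains to see that $d'=d$. Replace $B$ by $\zeta B$, $\zeta\in\C$. Duhamel's formula gives
\[
\partial_\zeta d'=\int\tr\big[(\mathsf r(t-,t)+d'P_+)B(t)\big]dt .
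\]
For small $\zeta$ insert the Neumann series for $\mathsf r/d'$. Its first term $\g(t-,t)=-P_+$ cancels, and we get
\[
\partial_\zeta\log d'=\sum_{j\ge2}(-\zeta)^{j-1}\tr(\g B)^j=\partial_\zeta\log d .
\]
Both $d$ and $d'$ are entire in $\zeta$ and equal $1$ at $\zeta=0$, so they coincide.
\end{proof}

We apply this to the span $\mathcal V=\mathcal V_{L,\Lambda}$ of the functions $e^{iks}\C^m$ in $L^2([-L/2,L/2],\C^m)$, where $k\in\frac{2\pi}L(\mathbb Z+\frac12)$, $|k|\le\Lambda$ and $L>6$. We take $\mathsf H=\kappa\kk$ with $\kk=-i\partial_s$. Multiplication operators are compressed to $\mathcal V$ without change of notation. The next lemma is a one-dimensional inequality of the kind studied in \cite{FLLS}, and the second half of its proof is Rumin's argument \cite{Ru}.

\begin{Lemma}\label{LT}
Let $P$ be an orthogonal projection in $\mathcal V_{L,\Lambda}$, $Y=P-P_+$ and $e(P)=-\tr(\kk Y)$. Then $e(P)\ge0$, and for every matrix function $V(s)$,
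\[
|\tr(VY)|\le c\,\|V\|\,e(P)^{1/2},
\]
with $c$ independent of $L$ and $\Lambda$.
\end{Lemma}

\begin{proof}
The operators $\Gamma_-=P_-YP_-$ and $\Gamma_+=-P_+YP_+$ lie between $0$ and $1$, and $Y^2=\Gamma_++\Gamma_-$. Thus
\[
e(P)=\tr|\kk|(\Gamma_++\Gamma_-)=\tr|\kk|Y^2\ge\sum_{k<0<l}(l-k)|Y_{kl}|^2 .
\]
There are at most $\xi L/2\pi$ pairs $k<0<l$ with $l-k=\xi$. Therefore
\[
\sum_{k<0<l}\frac{|V_{kl}|^2+|V_{lk}|^2}{l-k}\le\frac{\|V\|^2}{2\pi},
\]
and the Cauchy--Schwarz inequality handles the off-diagonal blocks of $Y$.

Let $\rho(s)$ be the trace of the kernel of $\Gamma_\pm$ at $(s,s)$, and let $\rho_y$ be the same quantity for the compression of $\Gamma_\pm$ to the frequencies $|k|>y$. At most $yL$ frequencies satisfy $|k|\le y$, so the triangle inequality gives $\sqrt\rho\le\sqrt{\rho_y}+\sqrt{my}$. Hence
\[
e(P)\ge\int_0^\infty\!\!\int\rho_y\,ds\,dy\ge\int\!\!\int_0^\infty(\sqrt\rho-\sqrt{my})_+^2\,dy\,ds=\frac{\|\rho\|^2}{6m}.
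\]
As $|\tr(V\Gamma_\pm)|\le\|V\|\|\rho\|$, the lemma follows.
\end{proof}

\subsection{The determinant of a smooth pair}\label{smooth}

Let $\Theta$ have coefficients in $C_c^\infty(M)$. We write $\hat f(\xi)=\int e^{-ix\cdot\xi}f\,dx$, identify $\xi$ with a complex number, and set, for $b\in\R$,
\[
q_b(\mu)=-\frac1{16\pi^3}\int_{\R^2}\Big(\frac{\xi-\mu^2\bar\xi}{\xi+\mu^2\bar\xi}-b\Big)\tr\big[\hat\Theta_\mu(\xi)\hat\Theta_\mu(-\xi)\big]\,d\xi .
\]
Fix $\mu=e^{-\eta+i\phi}$. Let $d_{L,\Lambda}$ be the determinant of Lemma \ref{fock} on $\mathcal V_{L,\Lambda}$, with $B$ from \eqref{frame}.

\begin{Proposition}\label{limit}
We have
\[
\Delta(\mu):=e^{-q_\kappa(\mu)}{\det}_3(1+G_\mu\Theta_\mu)=\lim_{L\to\infty}\lim_{\Lambda\to\infty}d_{L,\Lambda}.
\]
Moreover $|\Delta(\mu)|\le e^{c\|A\|^2}$, and if $\Delta(\mu)\ne0$ then
$\|\Delta(\mu)(1+G_\mu\Theta_\mu)^{-1}G_\mu\|\le6e^{c\|A\|^2}$.
\end{Proposition}

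\begin{proof}
The Hermitian part of $B$ is $\kappa V$, where $V=iA(v^\perp)$. The least eigenvalue of $\mathcal E+\re\mathcal B(t)$ is therefore
\[
\kappa\min_P\big\{e(P)+\tr[V(P-P_+)]\big\}\ge-c\|V(t,\cdot)\|^2,
\]
by Lemma \ref{LT}. So Lemma \ref{fock} applies with $\gamma_*\le c\|A\|^2$. We pass to the limit in
\[
d_{L,\Lambda}=\exp\big(-\tfrac12\tr(\g B)^2\big)\,{\det}_3(1+\g B).
\]

The block of $\g$ at frequency $k$ has operator norm and squared Hilbert--Schmidt norm $O(1/\kappa|k|)$. The cube of its $\mathfrak S_3$-norm is thus $O((\kappa k)^{-2})$. As $\Lambda\to\infty$, $\g$ converges in $\mathfrak S_3$ to the sum $\g_L$ of all blocks, and $\g B\to\g_LB$ in $\mathfrak S_3$. Summing a geometric series shows that $\g_L$ is convolution with
\[
\frac1{2L\sinh(\pi(\kappa t+is)/L)} .
\]
Since $B$ is supported in $M$, we may compress $\g_L$ to $L^2(\B_3)$ without changing $\det_3(1+\g_LB)$ or the compression of $(1+\g_LB)^{-1}\g_L$. As $L\to\infty$, the difference between the last kernel and $1/(2\pi(\kappa t+is))$ tends to zero uniformly on bounded sets. So the compression of $\g_L$ converges in $\mathfrak S_3$ to $G_\mu\cosh\eta$. The determinants $\det_3$ converge, and so do the resolvents when the limit determinant is non-zero.

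It remains to compute the trace. From the kernel of $\g$,
\[
\tfrac12\tr(\g B)^2=-\iint_{t>t'}\sum_{k<0<l}e^{-\kappa(l-k)(t-t')}\tr\big[B_{kl}(t')B_{lk}(t)\big]\,dt\,dt',
\]
where $B_{lk}(t)=L^{-1}\int e^{-i(l-k)s}B(t,s)\,ds$. For $\Lambda=\infty$, exactly $\xi_sL/2\pi$ pairs have $l-k=\xi_s$. The expression is then a Riemann sum in $\xi_s$, of a continuous and rapidly decreasing function. By Parseval's identity in $t$ its limit is
\[
-\frac1{8\pi^3}\int_{\xi_s>0}\frac{i\xi_s}{\xi_t+i\kappa\xi_s}\tr\big[\hat B(\xi)\hat B(-\xi)\big]\,d\xi,\qquad\xi=\xi_tv+\xi_sv^\perp .
\]
This equals $q_\kappa(\mu)$, because the integrand is even, $B=\Theta_\mu/\cosh\eta$, and
\[
\frac{\xi-\mu^2\bar\xi}{\xi+\mu^2\bar\xi}-\kappa=\frac{\kappa\xi_t+i\xi_s}{\xi_t+i\kappa\xi_s}-\kappa=\frac1{\cosh^2\eta}\,\frac{i\xi_s}{\xi_t+i\kappa\xi_s}.\qedhere
\]
\end{proof}

The function $\Delta$ is not holomorphic, since $\kappa$ depends on $|\mu|$, but the defect is explicit. If $A=0$ then $-\tr[\hat\Phi(\xi)\hat\Phi(-\xi)]=|\hat\Phi(\xi)|^2$, and we define
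\begin{equation}\label{adef}
a(\mu)=e^{-q_0(\mu)}{\det}_3(1+G_\mu\Phi)=e^{-\kappa\|\Phi\|^2/4\pi}\Delta(\mu).
\end{equation}
This function is holomorphic on $\D$, satisfies $|a|\le1$, and $a(0)=e^{-\|\Phi\|^2/4\pi}$ because $G_0=0$.

For a general pair we take $a=e^{-q_1}\det_3(1+G_\mu\Theta_\mu)$ instead. It is holomorphic at $\mu=0$, since the multiplier in $q_1$ is $O(\mu^2)$. We have $|q_1-q_\kappa|\le c\|\Theta\|^2$, as $(1-\kappa)\cosh^2\eta\le1$, and
\begin{equation}\label{a0}
a(0)=e^{-q_1(0)}{\det}_3(1+\bar\partial^{-1}A_-),\qquad|q_1(0)|\le c\|A\|^2 .
\end{equation}

In both cases, provided $a(0)\ne0$, put $R=a\,(1+G_\mu\Theta_\mu)^{-1}G_\mu$. By Proposition \ref{limit} its singularities are removable. We have $\|R\|\le6$ in the first case, while $|a|$ and $\|R\|$ are at most $6e^{c\|\Theta\|^2}$ in the second. Property (R1) and the identity $R=aG-R\Theta G$ follow from the definition.

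\subsection{The logarithmic estimate}

We prove (R2) for smooth $\Theta$ and $f$; then $u$ is smooth by ellipticity. Let $Z=\partial_t+i\kappa\partial_s$ and $\bar Z=\partial_t-i\kappa\partial_s$. Put $\mathbf u=(1,u)$, $\nu=|\mathbf u|^2$, and
\[
\alpha=\langle\bar Z\mathbf u,\mathbf u\rangle/\nu,\qquad\beta=\langle Z\mathbf u,\mathbf u\rangle/\nu .
\]
Then $\bar Z\log\nu=\alpha+\bar\beta$. Since $Z$ and $\bar Z$ commute, differentiation gives
\[
Z\alpha-\bar Z\beta=\Big(\frac{|\bar Z\mathbf u|^2}\nu-|\alpha|^2\Big)-\Big(\frac{|Z\mathbf u|^2}\nu-|\beta|^2\Big),
\]
and both brackets are non-negative. By \eqref{frame}, $|Z\mathbf u|^2\le g^2\nu$ with $g^2=|B|^2+4|\mu|^2|f|^2$. Consequently
\[
(\partial_t^2+\kappa^2\partial_s^2)\log\nu\ge2\re\bar Z\beta-g^2,\qquad|\beta|\le g .
\]
Test this against a fixed non-negative function $\varphi(t,s)\in C_c^\infty(\B_3)$ that equals $5-t^2$ on $\B_2$. Uniformly in $0<\kappa<1$ we obtain
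\begin{equation}\label{logest}
\int_{\B_2}\log\nu\le c\Big(1+\|g\|^2+\int_{\operatorname{supp}\varphi\setminus\B_2}\log\nu\Big),
\end{equation}
which implies (R2).

\subsection{Passage to finite energy}

Let $\Theta$ be any pair. Approximate it in $L^2$ by pairs $\Theta_j$ with coefficients in $C_c^\infty(M)$. We take them uniformly bounded if $\Theta$ is bounded, and without connection if $A=0$. Suppose that
\begin{equation}\label{nonzero}
\liminf_j|a_j(0)|>0 .
\end{equation}
By Montel's theorem, along a subsequence $a_j\to a$ and $R_j(\mu)\to R(\mu)$ in the weak operator topology. The limits are holomorphic and obey the same bounds. In (R1), and in $R=aG-R\Theta G$ for bounded $\Theta$, each product pairs a weakly convergent factor with a strongly convergent one, so these identities persist.

For (R2), take $f_j\to f$ with $f_j\in C_c^\infty(M)$, and let $u_j=R_j(\mu)f_j/a_j(\mu)$. Then $u_j\to u$ weakly in $L^2$, and $X_\mu u_j$ is bounded in $L^1$. As $X_\mu$ is elliptic, $u_j\to u$ in $L^1_{loc}(\B_3)$. The function $\log(1+|\cdot|^2)$ is Lipschitz, so \eqref{logest} holds for $u$.

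When $A=0$, \eqref{nonzero} follows from \eqref{adef}. This proves Theorem \ref{resolvent}(a).

For part (b) we must arrange \eqref{nonzero}. Cwikel's inequality \cite[Theorem 4.2]{Si} bounds the weak $\mathfrak S_4$-norm of $g(x)|D|^{-1/2}$ by $c\|g\|_{L^4(\R^2)}$. Hence $\bar\partial^{-1}A_-$ acts on $\dot H^{1/2}(\R^2)$ with $\mathfrak S_3$-norm at most $c\|A\|$. For smooth $A$ it has the same non-zero eigenvalues, with multiplicities, on $\dot H^{1/2}$ as on $L^2(\B_3)$. By \eqref{a0} and the continuity of $\det_3$, condition \eqref{nonzero} holds if
\[
D_A=\bar\partial+A_-:\dot H^{1/2}\to\dot H^{-1/2}
\]
is injective. This operator is Fredholm of index zero.

Let $O=\{1/2<|x|<1\}$. Among the connections $A'$ with coefficients in $C_c^\infty(O)$, choose one minimising $\dim\ker D_{A+A'}$, and rename $A+A'$ as $A$. Suppose the minimum is positive. Take non-zero $w$ and $w'$ in the kernels of $D_A$ and of its transpose. By minimality and first order perturbation theory, $\int w'^{\,T}A_-''w=0$ for all $A''$ with coefficients in $C_c^\infty(O)$. Here $A''_-$ is an arbitrary complex matrix function, and $w,w'$ are smooth for $|x|>1/2$. So one of them, say $w$, vanishes on an open subset of $O$. In $\{|x|>1/2\}$, $w$ is locally an invertible matrix times a holomorphic vector. Hence $w$ has compact support.

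Let $b$ be the maximum of $x_1$ on $\operatorname{supp}w$. As $w\in L^4$, the Hardy--Littlewood--Sobolev inequality gives
\[
\|e^{\omega z}w\|_{L^4}\le c\|e^{\omega z}A_-w\|_{L^{4/3}},\qquad\omega>0 .
\]
For small $\epsilon$ the $L^2$-norm of $A_-$ on $\{b-\epsilon<x_1<b\}$ is small, and the contribution of that strip can be absorbed. This leaves $\|e^{\omega z}w\|_{L^4}=O(e^{\omega(b-\epsilon)})$ as $\omega\to\infty$, which contradicts the definition of $b$. Theorem \ref{resolvent} is proved.

\subsection{Proof of Theorem \ref{planch}}

Let $\Phi\in C_c^\infty(M)$. We claim that, uniformly in $\phi$,
\begin{equation}\label{bdry}
\lim_{\eta\to0}|a(e^{-\eta+i\phi})|^2=\det(1-H_\phi^*H_\phi).
\end{equation}

Work first on $\mathcal V_{L,\Lambda}$, where now $B=\Phi/\cosh\eta$ is skew-Hermitian. Let $\psi(t)=\mathcal T(t,-3)\Omega$, and let $\omega$ solve $\dot\omega=-\mathcal B\omega$, $\omega(-3)=\Omega$. Then
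\[
\frac d{dt}|\psi-\omega|^2=-2\re\langle\mathcal E\psi,\psi-\omega\rangle\le\tfrac12\langle\mathcal E\omega,\omega\rangle .
\]
Let $\mathsf U(t,t')$ be the unitary propagator of $\dot w=-Bw$, and put $P(t)=\mathsf U(t,-3)P_+\mathsf U(t,-3)^*$. The unit vector $\omega(t)$ spans the top exterior power of the range of $P(t)$, so $\langle\mathcal E\omega,\omega\rangle=\kappa\,e(P(t))$. By Lemma \ref{LT},
\[
\Big|\frac d{dt}e(P)\Big|=\big|\tr\big([\kk,B](P-P_+)\big)\big|\le c\|\partial_sB(t,\cdot)\|\,e(P)^{1/2}.
\]
Hence $e(P(t))\le c_\Phi$, and $|d_{L,\Lambda}-\langle\omega(3),\Omega\rangle|\le c_\Phi\sqrt\kappa$. Furthermore
\[
|\langle\omega(3),\Omega\rangle|^2=\det(1-H^*H),\qquad H=P_-\mathsf U(3,-3)^*P_+ .
\]

Let $\Lambda\to\infty$. The propagators converge strongly, and $[P_+,B(t)]$ converges in Hilbert--Schmidt norm. So $H$ converges in that norm too, by the formula
\[
[P_+,\mathsf U(3,-3)]=-\int\mathsf U(3,t)[P_+,B(t)]\mathsf U(t,-3)\,dt .
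\]
The limit has entries $L^{-1}\hat h(k-l)$ for $k<0<l$, where $h=C_{\Phi/\cosh\eta}(\cdot,\phi)-\id\in C_c^\infty(\R)$. It is unitarily equivalent to a step function approximation of the kernel $\hat h(k-l)/2\pi$ of $P_-hP_+$, and this approximation converges in $L^2$ as $L\to\infty$. Finally let $\eta\to0$. Proposition \ref{limit} and \eqref{adef} give \eqref{bdry}.

The inner-outer factorisation of $a$ yields
\[
\log|a(0)|=\log|\vartheta(0)|+\frac1{2\pi}\int_0^{2\pi}\log|a(e^{i\phi})|\,d\phi,
\]
which is \eqref{pl2}. The zeros of $\vartheta$ are the points where $1+G_\mu\Phi$ has a kernel, and Liouville's theorem identifies this kernel with the decaying solutions. Suppose $\|\Phi\|_\infty<1/6$. Then there are no zeros, since $\|G_\mu\|\le6$. Also $\|H_\phi\|\le1/3$, so the limit \eqref{bdry} is continuous and positive. Hence $1/a$ is bounded and $\vartheta$ is constant.

For $\Phi\in L^2$ take smooth $\Phi_j\to\Phi$. By Duhamel's formula $C_{\Phi_j}(\cdot,\phi)\to C_\Phi(\cdot,\phi)$ in $L^2(ds)$, so the operators $H_\phi$ converge strongly. Schatten norms are lower semicontinuous under such convergence, and Fatou's lemma gives the first inequality in \eqref{pl1}.

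In particular $\int\|P_-C_\Phi P_+\|_{\mathfrak S_2}^2d\phi\le\|\Phi\|^2$. Reflecting $\Phi$ in a diameter gives the same bound with $P_+$ and $P_-$ exchanged. The kernel of $[P_+,C_\Phi]$ has modulus $|C_\Phi(s,\phi)-C_\Phi(s',\phi)|/(2\pi|s-s'|)$, so adding the two bounds proves the second inequality.\qed

\section{Proofs of uniqueness, stability and consistency}\label{prf2}

\subsection{Boundary values}

Let $(a,R)$ be a bounded resolvent for $\Theta$.

\begin{Lemma}\label{radial}
Fix $\phi$. Let $w\in L^2$ have compact support in $\B_3$, and suppose $g=(\partial_t+\Theta)w\in L^2$. Then
\[
\|R(re^{i\phi})g-a(re^{i\phi})w\|\to0\quad\text{as }r\to1 .
\]
\end{Lemma}

\begin{proof}
For $w\in C_c^\infty(\B_3)$ this follows from (R1) and the boundedness of $R$. It therefore suffices to approximate $(w,g)$ in $L^2\times L^2$ using such $w$. Setting $w$ to zero on the lines where $\int|g|\,dt$ is large reduces us to bounded $w$. Then $\partial_tw\in L^2$. The mollifications $w_\epsilon$ satisfy $\partial_tw_\epsilon\to\partial_tw$ in $L^2$, and $\Theta w_\epsilon\to\Theta w$ in $L^2$ by dominated convergence.
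\end{proof}

Fix $\chi\in C_c^\infty(\B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $M$. Let $A=0$, take $(a,R)$ from Theorem \ref{resolvent}(a), and let $f$ be a function. Put $F(\mu)=R(\mu)f$ and $u=T_\Theta f$. Apply the lemma to $w=\chi u_\phi$, for which $g=f+(\partial_t\chi)u_\phi$. As $|u|\le|I_\Theta f|$ outside $M$, we find for almost every $\phi$ that
\begin{equation}\label{approx}
\|F(e^{i\phi})-a(e^{i\phi})\chi u_\phi\|\le c\,\|I_\Theta f(\cdot,\phi)\|_{L^2(ds)} .
\end{equation}

The next lemma cancels the denominator $a$. We write $\mathcal P$ for the Poisson integral.

\begin{Lemma}\label{cancel}
Let $F\in H^2(\D,L^2(M))$ satisfy $F(e^{i\phi})=a(e^{i\phi})u_\phi$ almost everywhere, where $u\in L^2(M\times[0,2\pi))$. Suppose that for some $h\in L^1(\partial\D)$,
\[
\int_M\log(1+|F/a|^2)\,dx\le\mathcal P[h]\quad\text{wherever }a\ne0 .
\]
Then $F/a\in H^2(\D,L^2(M))$.
\end{Lemma}

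\begin{proof}
For a measurable set $O\subset M$, the function $\mathcal M_O=\int_O\log(1+|F/a|^2)\,dx$ is subharmonic off the zeros of $a$. It is locally bounded, so it extends subharmonically to $\D$. Since $0\le\mathcal M_O\le\mathcal P[h]$, its restrictions to the circles $|\mu|=r$ are uniformly integrable. Hence $\mathcal M_O$ is at most the Poisson integral of its radial limit $\int_O\log(1+|u_\phi|^2)\,dx$.

As $O$ is arbitrary, for each $\mu$ and almost every $x$ Jensen's inequality gives
\[
\log(1+|F/a|^2)\le\mathcal P\big[\log(1+|u(x,\cdot)|^2)\big]\le\log\mathcal P\big[1+|u(x,\cdot)|^2\big].
\]
Thus $\|F/a\|^2\le\mathcal P[\|u_\phi\|^2]$, and the lemma follows.
\end{proof}

\subsection{Proofs of Theorems \ref{linear} and \ref{unique}}

\begin{proof}[Proof of Theorem \ref{linear}]
If $A=0$, use Theorem \ref{resolvent}(a) and put $M'=M$. Otherwise rescale $M$ to $M'=\overline\B_{1/2}$, and modify $\Theta$ outside $M'$ as in Theorem \ref{resolvent}(b). Solutions supported in $M'$ are the same for the original and the modified equation.

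The function $F(\mu)=R(\mu)f_\mu$ is bounded and holomorphic on $\D$, because $R(0)=0$. For almost every $\phi\in\Sigma$ the solution $u_\phi$ is supported in $M'$, and Lemma \ref{radial} gives $F(e^{i\phi})=a(e^{i\phi})u_\phi$. So the restriction of $F$ to $\B_3\setminus M'$ has zero boundary values on a set of positive measure. It therefore vanishes identically.

Passing to the limit in (R1), we see that $(\partial_t+\Theta)F(e^{i\phi})=a(e^{i\phi})f$ for almost every $\phi\in[0,2\pi)$. As $F(e^{i\phi})$ is supported in $M'$, uniqueness for ordinary differential equations gives $F(e^{i\phi})=a(e^{i\phi})u_\phi$. Since $a(e^{i\phi})\neq0$ almost everywhere, $u$ is supported in $M'$ for almost all directions.

By (R2) the hypothesis of Lemma \ref{cancel} holds with constant $h$. Hence the negative Fourier coefficients of $u$ in the variable $\phi$ vanish. The same argument for $\bar\Theta$, $\bar f$ and $\bar u$ shows that the positive ones vanish.
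\end{proof}

\begin{proof}[Proof of Theorem \ref{unique}]
We use the usual pseudo-linearisation \cite{PSU,MNP19}. Let $\Theta$ act on $\C^{n\times n}$ by $\Theta Z=\mathcal AZ-Z\mathcal A'$. This is a pair of size $n^2$, with $\|\Theta\|^2\le2n(\|\mathcal A\|^2+\|\mathcal A'\|^2)$. The unitary matrix $W=U_{\mathcal A}U_{\mathcal A'}^{-1}$ solves $\partial_tW+\Theta W=0$, so
\begin{equation}\label{pseudo}
W-\id=T_\Theta(\mathcal A'-\mathcal A),\qquad C_{\mathcal A}C_{\mathcal A'}^{-1}-\id=I_\Theta(\mathcal A-\mathcal A').
\end{equation}
By Theorem \ref{linear}, $W$ depends on $x$ alone and equals $\id$ outside $M$. The parts of its equation that are odd and even in $v$ read $dW=WA'-AW$ and $\Phi W=W\Phi'$. If $A=A'=0$, the first of these forces $W=\id$.
\end{proof}

\subsection{Proof of Theorem \ref{stab}}

We may assume $\delta>0$. Let $\Theta$ be as in \eqref{pseudo} for the fields $\Phi$ and $\Psi$. Put $f=\Psi-\Phi$, $u=T_\Theta f$, $F=Rf$, and let $\delta_\phi=\|(C_\Phi-C_\Psi)(\cdot,\phi)\|_{L^2(ds)}$. By \eqref{approx},
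\begin{equation}\label{ext}
\|F\|_{H^2(\D,L^2(\Ann))}\le c\,\delta .
\end{equation}
We first show that
\begin{equation}\label{Wsmall}
\int_0^{2\pi}\|u_\phi\|_{L^2(M)}^2\,d\phi\le\frac{c\,E^2}{\log(1/\delta)} .
\end{equation}
If $a(0)\le\sqrt\delta$ then $\log(1/\delta)\le cE$, and \eqref{Wsmall} holds because $u$ is bounded.

Otherwise, run a Brownian motion in $\D$ from $0$ until it exits, at a uniformly distributed point $e^{i\phi}$. Stop it earlier if it reaches a point where $|a|\le\sqrt\delta$ or $\|F\|_{L^2(\Ann)}\ge\sqrt\delta$, and let $\mathcal G$ be the event that this happens. Along the path, $-\log|a|$ is a non-negative supermartingale and $\|F\|_{L^2(\Ann)}^2$ is a bounded submartingale. The maximal inequalities and \eqref{ext} give
\[
\Pr(\mathcal G)\le\frac{2\log(1/a(0))}{\log(1/\delta)}+c\,\delta\le\frac{c\,E}{\log(1/\delta)} .
\]
The function
\[
\mathcal M(\mu)=\int_M\log\frac{1+|\id+F(\mu)/2a(\mu)|^2}{1+n}\,dx
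\]
is subharmonic where $a\ne0$, and $\mathcal M(0)=0$. By (R2) it stays between $-c$ and $cE$ along the stopped path.

On $\mathcal G^c$, the functions $a$ and $F$ converge along the path to their boundary values almost surely, and $|a(e^{i\phi})|\ge\sqrt\delta$. Since $\id+u$ is unitary, $|\id+u/2|^2=n-|u|^2/4$. So by \eqref{approx} the limit of $\mathcal M$ on $\mathcal G^c$ is at most
\[
-\frac{\|u_\phi\|^2_{L^2(M)}}{4(n+1)}+\frac{c\,\delta_\phi}{\sqrt\delta} .
\]
Optional stopping now gives
\[
\mathbb E\big[1_{\mathcal G^c}\|u_\phi\|^2_{L^2(M)}\big]\le cE\Pr(\mathcal G)+c\sqrt\delta .
\]
The event $\mathcal G$ contributes at most $c\Pr(\mathcal G)$ to $\mathbb E\|u_\phi\|^2_{L^2(M)}$, and \eqref{Wsmall} follows.

If $\|\psi\|_{C^1}\le1$, then for every $\phi$ an integration by parts gives
\[
|\langle f,\psi\rangle|=|\langle(\partial_t+\Theta)u_\phi,\chi\psi\rangle|\le c\sqrt E\,\big(\|u_\phi\|_{L^2(M)}+\delta_\phi\big).
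\]
Averaging in $\phi$ proves the first assertion.

For the second, let $\mu\to0$ in (R1) to get $\bar\partial F'(0)=a(0)f$. Test this against $z^k\chi_1$, where $\chi_1\in C_c^\infty(\B_3)$ equals one on $\B_2$. By \eqref{ext}, $a(0)|\int fz^k|\le c_k\delta$, and $a(0)\ge e^{-nE}$. Taking adjoints gives the same bound for $\bar z^k$.\qed

\subsection{Proof of Theorem \ref{info}}

By \eqref{pseudo} and its derivative (cf.~\cite[Lemma 6.1]{MNP21}), we have $|C_\Phi-C_\Psi|=|I_\Theta(\Phi-\Psi)|$, and $|\mathbb I_\Phi h|=|I_\Theta h|$ when $\Psi=\Phi$. As $\Phi$ and $\Psi$ range over $\mathcal K$, the field $\Theta$ ranges over a compact set of bounded elements of $\mathcal Y$, of size $n^2$. It is therefore enough to prove two things: that $I_\Theta:H_M^{-1/2}\to L^2_\lambda$ is bounded and norm continuous in $\Theta\in\mathcal Y$, and that it is bounded below for each bounded $\Theta\in\mathcal Y$. The last statement of the theorem then follows from the Lax--Milgram lemma.

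\smallskip

\textbf{Closed range.} By the Fourier slice theorem, $\|I_0f\|\simeq\|f\|_{H^{-1/2}}$. For $\Theta'\in C_c^\infty(M)$, the operators $I_{\Theta'}^*I_{\Theta'}$ and $T_{\Theta'}^*\chi^2T_{\Theta'}$ have kernels of the form $b(x,r,v)/r$ in polar coordinates $y=x+rv$. The amplitudes $b$ are smooth up to $r=0$, where they do not depend on $\Theta'$, because parallel transport is unitary. These operators are thus pseudo-differential of order $-1$, and they differ from those for $\Theta'=0$ by operators of order $-2$. Consequently
\[
\|I_{\Theta'}f\|+\|\chi T_{\Theta'}f\|\le c\|f\|_{H^{-1/2}}+c_{\Theta'}\|f\|_{H^{-1}},\qquad
\|f\|_{H^{-1/2}}\le c\|I_{\Theta'}f\|+c_{\Theta'}\|f\|_{H^{-1}},
\]
with $c$ independent of $\Theta'$.

For any $\Theta,\Theta'\in\mathcal Y$, Duhamel's formula and the Cauchy--Schwarz inequality on each line give
\[
\|(I_\Theta-I_{\Theta'})f\|+\|\chi(T_\Theta-T_{\Theta'})f\|\le c\|\Theta-\Theta'\|_{\mathcal Y}\|\chi T_{\Theta'}f\| .
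\]
So $I_\Theta$ and $\chi T_\Theta$ are bounded on $H_M^{-1/2}$ and continuous in $\Theta$. Taking $\Theta'$ smooth and close to $\Theta$, we also get
\[
\|f\|_{H^{-1/2}}\le c\|I_\Theta f\|+c_\Theta\|f\|_{H^{-1}}.
\]
Hence $I_\Theta$ has closed range.

\smallskip

\textbf{Injectivity.} By \eqref{approx} with $\Theta=0$, the map $f\mapsto Gf$ is bounded from $H_M^{-1/2}$ to $H^2(\D,L^2(\B_3))$. For bounded $\Theta$ the same then holds for
\[
f\mapsto F=aGf-R\Theta Gf,
\]
and \eqref{approx} extends to $f\in H_M^{-1/2}$ by density.

Suppose $I_\Theta f=0$. Then $u=T_\Theta f$ vanishes outside $M$, $F=au$ on the circle, and $F=0$ on $\Ann$. Apply (R2) with the source $\Theta G_\mu f$, for which the solution is $G_\mu f-F/a$. It gives
\[
\int_M\log(1+|F/a|^2)\le c_\Theta\big(1+\|G_\mu f\|^2\big),
\]
and the right hand side is at most the Poisson integral of its boundary values. By Lemma \ref{cancel}, and since $F(0)=0$, the function $u$ has only strictly positive Fourier modes in $\phi$. By complex conjugation it has only strictly negative ones. So $u=0$ and $f=(\partial_t+\Theta)u=0$.\qed

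\subsection{Proof of Theorem \ref{post}}

We need the forward estimate
\begin{equation}\label{fwd}
\|C_\Phi-C_\Psi\|^2_{L^2_\lambda}\le c\,(1+\|\Phi\|+\|\Psi\|)\,\|\Phi-\Psi\|_{H^{-1/2}} .
\end{equation}
With $f=\Psi-\Phi$ and $u=T_\Theta f$ we have $\partial_t|u|^2=2\re\langle f,u\rangle$. So the left hand side of \eqref{fwd} is at most $c|\langle f,\int\chi u_\phi\,d\phi\rangle|$. The velocity averaging lemma \cite{GLPS} states that
\[
\Big\|\int w\,d\phi\Big\|_{H^{1/2}}\le c\,(\|w\|+\|v\cdot\nabla_xw\|),\qquad w\in L^2(\R^2\times S^1).
\]
Applied to the bounded function $w=\chi u$, it proves \eqref{fwd}.

From now on constants may depend on $r$, $\sigma$ and $\Sigma$. The prior lives on a space of dimension at most $cJ^2$, and its Cameron--Martin norm is $J\|\cdot\|$. Let $h$ be the orthogonal projection of $\theta_0$ onto that space. Then $\theta_0-h$ has mean zero on each square. By Poincar\'e's inequality and interpolation, $\|\theta_0-h\|_{H^{-1/2}}\le cJ^{-1/2}$.

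Under $\Pi$ we have $E^\Pi\|\theta\|^2\le c$, and $E^\Pi\|\theta\|_{H^{-1/2}}^2\le c/J$ by the embedding $L^{4/3}\subset H^{-1/2}$. Markov's inequality and the Cameron--Martin theorem therefore give
\[
\Pi\big(\|\theta-h\|\le c,\ \|\theta-h\|_{H^{-1/2}}\le cJ^{-1/2}\big)\ge\tfrac12e^{-r^2J^2/2}.
\]
On this set $N\|C_\theta-C_{\theta_0}\|^2_{L^2_\lambda}\le cNJ^{-1/2}\le cJ^2$, by \eqref{fwd}. On the other hand, $\Pi(\|\theta\|>r')\le e^{-r'^2J^2/4}$ for large $r'$. The standard lower bound for the denominator of the posterior (\cite[Lemma 8.1]{GGV}, \cite[Lemma 4.1]{MNP21}) then shows that $\Pi(\|\theta\|>r'|D_N)\to0$ for a fixed $r'\ge r$.

The map $\theta\mapsto C_\theta$ is uniformly bounded and Lipschitz for the $L^2$-norms. So the Hellinger distance between two sampling laws is equivalent to the $L^2$-distance between the regression functions, and the $\epsilon$-entropy of the ball $\{\|\theta\|\le r'\}$ in the support of $\Pi$ is at most $cJ^2\log(c/\epsilon)$. By \cite[Theorem 2.1]{GGV}, applied to the prior conditioned on this ball, the posterior concentrates on
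\[
\big\{\|\theta\|\le r',\ \|C_\theta-C_{\theta_0}\|_{L^2}\le N^{-1/10}\log N\big\},
\]
where $L^2$ refers to the law of the $X_i$. All bounds are uniform in $\|\theta_0\|\le r$. With full data, Theorem \ref{stab} completes the proof.

For directions in $\Sigma$, note that the ball of radius $r'$ in $L^2(M,\mathfrak{so}(n))$ is compact for $\|\cdot\|_*$, which induces the weak topology on it. The map $\theta\mapsto C_\theta|_{[-1,1]\times\Sigma}$ is continuous on this ball by \eqref{fwd}, and injective by Theorem \ref{unique}. Its inverse is therefore uniformly continuous, which gives the second assertion.\qed

\end{document}
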